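\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\def\R{\mathbb R}\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}
\def\D{\mathcal D}\def\G{\mathcal G}\def\K{\mathcal K}\def\SS{\mathcal S}
\def\M{\overline{\mathcal M}}\def\T{\mathsf T}
\def\cs{\mathrm{cs}}\def\ev{\mathrm{ev}}\def\hol{\mathrm{hol}}
\def\ad{\mathrm{ad}\,}\def\vol{\mathrm{vol}}
\def\qed{\hfill$\square$\par\vspace{3mm}}
\def\sect#1{\par\vspace{5mm}\noindent{\bf #1}\par\vspace{2mm}}
\def\sub#1{\par\vspace{3mm}\noindent{\em #1}\par\vspace{1mm}}
\def\stm#1{\par\vspace{3mm}\noindent{\sc #1}\ }
\def\pf{\par\vspace{2mm}\noindent{\it Proof.}\ }

\centerline{\Large\em The stable Atiyah--Jones conjecture}
\centerline{\Large\em in instanton Floer theory}
\vspace{5mm}

\begin{quote}{\small We show that, on any closed oriented Riemannian
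three-manifold, the category of flat connections and broken instantons has
the weak homotopy type of the space of all connections modulo gauge. No
transversality is assumed. This answers a question of Cohen, Jones and Segal
for the Chern--Simons functional. We also obtain the stable Atiyah--Jones
conjecture on every cylinder.}\end{quote}

An instanton on an oriented Riemannian four-manifold $X$ is a connection of
finite energy whose curvature satisfies $F_A^+=0$. Atiyah and Jones [AJ]
predicted that, as the charge grows, the moduli space of framed instantons
acquires the homotopy type of the space of all framed connections. Taubes
[Ta] proved the stable form of this prediction for closed $X$: each relative
homotopy class dies after enough small instantons are patched in. Gravesen
[Gr] gave a holomorphic treatment for $S^4$. Ranges growing with the charge
were obtained for $S^4$ in [BHMM], for ruled surfaces in [HM], and for
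rational surfaces by Gasparim [Ga].

In [Ga] an instanton on a blow-up is described by its parts on the two sides
of a three-sphere. Cutting along an arbitrary three-manifold $Y$ leads to
Floer theory. Flat connections on $Y$ are the critical points of the
Chern--Simons functional on the space $\B(Y)$ of framed connections modulo
gauge, and instantons on $\R\times Y$ are the flow lines joining them.
Together they form the flow category $\C(Y)$. Cohen, Jones and Segal [CJS1]
introduced such categories and raised the question of when their classifying
spaces recover the underlying infinite dimensional manifold. In [CJS2] they
relate this question, for the symplectic action, to stability of spaces of
holomorphic spheres. For the Chern--Simons functional on the round $S^3$ it
is a form of the stable Atiyah--Jones theorem. In this paper we answer it for
all three-manifolds.

\stm{Theorem}{\it Let $Y$ be a closed connected oriented Riemannian
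three-manifold, $G$ a compact connected semisimple Lie group, and $P\to Y$ a
principal $G$-bundle that admits a flat connection. Then the natural map
$$B\C(Y)\longrightarrow\B(Y)$$ is a weak homotopy equivalence.}
\vspace{3mm}

We also prove the stable Atiyah--Jones conjecture for broken instantons on
$\R\times Y$ with arbitrary flat limits, where stabilisation is concatenation
with an instanton (Theorem 5.3). For the trivial limits, the group completion
of the monoid of broken instantons is the based gauge group of $Y$ (Corollary
5.4).

The metric is arbitrary, flat connections may be degenerate or reducible, and
instantons may be obstructed. In finite dimensions the analogous theorem
fails without transversality, as Calle and Liu showed [CL]. Our results are
stable ones and concern the unperturbed functional. We do not obtain a range
at a fixed charge.

Taubes' patching cannot be applied directly to the morphisms of $\C(Y)$. A
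compact family of morphisms has necks of unbounded length, on which the
linearised equation need have neither a bounded right inverse nor a spectral
gap. Moreover, the patching must commute with composition. We construct a
{\em cap}, which stops a flow line at any chosen moment and sends it to a
fixed flat connection, changing its past by an exponentially small amount.
The cap can slide along a trajectory and through its breaking points.

The patching of many small instantons, and the potential norms used to
correct it, are due to Taubes [Ta] and were developed by Donaldson [Do]. The
closest construction on a cylinder is that of Matsuo and Tsukamoto [MT] on
$\R\times S^3$, where positive curvature gives the linear estimate. Our
estimate instead combines two classical ideas: the convexity method of Agmon
and Nirenberg [AN], and the mass term produced by many small obstacles [CM].

The proof is organised as follows. We define the flow category, bound the
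length of flow lines and state the capping result (section 1). We cut off a
flow line in a slab and fill the slab with small instantons (section 2). We
invert the linearised equation using a weight whose convexity is dictated by
the speed of the flow line (section 3), and solve the nonlinear equation
(section 4). Finally we slide the cap to contract the classifying space of
the category of flow lines before division by the gauge group (section 5).

\sect{1. The flow category}

Fix $Y,G,P$ as in the theorem, and an invariant inner product on $\mathfrak
g$. Let $\A$ be the space of smooth connections on $P$ and $\G$ the gauge
group, both with the $C^\infty$ topology. Let $\G_0\subset\G$ be the subgroup
that is trivial over a base point. Then $\A\to\B(Y)=\A/\G_0$ is a principal
$\G_0$-bundle. The Chern--Simons functional $\cs\colon\A\to\R$ has $L^2$
gradient $*F_A$, and each gauge transformation changes it by a constant. A
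{\em flow line} is a solution of
$$\dot A=-*F_A.$$
Equivalently, it is an anti-self-dual connection in temporal gauge on a
cylinder. We write $Z=\R\times Y$ and $Z_j=[j,j+1]\times Y$.

\stm{Definition 1.1}(cf.\ [CJS2]) A {\em piecewise flow line} is a continuous
path $\gamma\colon[0,e]\to\A$, $e\ge0$, such that $\gamma(0)$ is flat,
$\cs(\gamma(s))=\cs(\gamma(0))-s$, only finitely many $\gamma(s)$ are flat,
and away from these $\gamma$ is a reparametrised flow line. Convergence means
convergence of $e$ and uniform convergence of the paths, extended by
constants.

Let $R$ be a nonempty $\G$-invariant set of flat connections. The topological
category $\widetilde\C_R$ has object space $R$. Its morphisms are the
piecewise flow lines with both ends in $R$, composed by concatenation $*$. We
set $\C_R=\widetilde\C_R/\G_0$. When $R$ consists of all flat connections,
this is $\C(Y)$.
\vspace{3mm}

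The classifying space is the thick realisation of the nerve, formed in
compactly generated spaces. Its points are written
$[\gamma_1,\dots,\gamma_n;p_0,\dots,p_n]$ with $p\in\Delta^n$. For such a
point put $\gamma=\gamma_1*\cdots*\gamma_n$, let $s_0=0$, and let $s_i$ be
the parameter at which $\gamma_i$ ends. The formula
$$\ev[\gamma_1,\dots,\gamma_n;p]=\gamma\Big(\sum p_is_i\Big)$$
defines an equivariant map $B\widetilde\C_R\to\A$. It induces the natural map
$B\C_R\to\B(Y)$ of the theorem.

\stm{Lemma 1.2}(cf.\ [AN]) {\it Two flow lines on a closed interval that
agree at one time agree at all times.}

\pf Their difference satisfies $\dot b=-Lb$, where $L=*d_A$ and $A$ is their
average. Since $L$ is symmetric, $(\log\|b\|_{L^2})''\ge-\|\dot L\|$ wherever
$b\neq0$. The operators $\dot L$ are locally uniformly bounded, so
$\log\|b\|_{L^2}$ cannot tend to $-\infty$ in finite time.\qed

We also use the \L ojasiewicz--Simon inequality.

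\stm{Theorem}([Si], [MMR]) {\it For each flat $\alpha$ there are
$\kappa\in[\frac12,1)$ and $C$ such that
$|\cs(A)-\cs(\alpha)|^\kappa\le C\|F_A\|_{L^2}$ for all $A$ near $\alpha$.}
\vspace{3mm}

We recall the argument, which is independent of the group. In Coulomb gauge
write $A=\alpha+h+b$, with $h$ harmonic and $b$ coexact. The coexact part of
the equation $*F=0$ has a unique small solution $b(h)$, analytic in $h$, and
$\|b-b(h)\|_{H^1}\le C\|F_A\|_{L^2}$. Hence $f(h)=\cs(\alpha+h+b(h))$
satisfies $|\cs(A)-f(h)|\le C\|F_A\|_{L^2}^2$ and $|\nabla f(h)|\le
C\|F_A\|_{L^2}$. Now apply the finite dimensional \L ojasiewicz inequality to
$f$.

Fix a flat connection $\theta$ and a compact set $\K\subset\A$ containing it.
Let $\SS$ be the space of flow lines $A\colon(-\infty,0]\to\K$, with the
$C^\infty_{\rm loc}$ topology.

\stm{Lemma 1.3}{\it The space $\SS$ is compact, $A\mapsto A(0)$ is an
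embedding, and there is a constant $C$ such that for all $A\in\SS$}
$$\sum_{j<0}\ \sup_{Z_j}|\dot A|\le C.$$

\pf The flow equation bounds all derivatives of $A$, so the first two claims
follow from the Arzel\`a--Ascoli theorem and Lemma 1.2. Cover the flat
connections in $\K$ by finitely many \L ojasiewicz neighborhoods, with
critical values $c_i$. At the nonflat points of $\K$ we get, for some
$\kappa<1$,
$$\|F_A\|_{L^2}^{-1}\le C\Big(1+\sum_i|\cs(A)-c_i|^{-\kappa}\Big).$$
Along a nonconstant flow line
$\|F_A\|_{L^2}\,dt=\|F_A\|_{L^2}^{-1}|d\,\cs|$. Since $\cs$ is bounded on
$\K$, it follows that $\int\|F_A\|_{L^2}dt\le C$. The curvature on the
cylinder solves the linear elliptic system $d_AF=d_A^*F=0$, whose
coefficients have uniformly bounded derivatives. Therefore
$\sup_{Z_j}|\dot A|\le C\int_{j-1}^{j+2}\|F_A\|_{L^2}dt$ for $j\le-2$.\qed

Sections 2 to 4 prove the following result.

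\stm{Proposition 1.4}{\it To each $A\in\SS$ one can assign a flow line
$A^\sharp\colon\R\to\A$ and an element $u_A\in\G$, both continuous in $A$,
such that for every $k$
$$\|A^\sharp(t)-A(t)\|_{C^k}\le C_ke^{t/2}\quad(t\le0),$$
$$\|A^\sharp(t)-u_A\theta\|_{C^k}\le C_ke^{-t/2}\quad(t\ge0),$$
with $C_k$ independent of $A$. The map $u\colon\SS\to\G$ is homotopic to the
constant map $u_\theta$.}

\sect{2. Patching instantons into a slab}

Let $W=[-1,0]\times Y$ and $J=[-2,1]\times Y$. Fix a smooth function
$\beta(t)$ equal to $1$ for $t\le-1$ and to $0$ for $t\ge0$. For $A\in\SS$
the connection
$$\widehat A=\theta+\beta(A-\theta)$$
on $Z$ is anti-self-dual outside $W$.

The construction has a large parameter $M$ and a small parameter $\delta$,
chosen after $M$. Constants $C$ are independent of $A,M,\delta$ and of the
index $j$, whereas $C_M$ may depend on $M$. The symbol $o(1)$ refers to
$\delta\to0$ with $M$ fixed, uniformly in $A$.

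Let $r_x$ denote distance from $x\in Z$, and put
$$[h]_j=\sup_{x\in Z}\int_{Z_j}|h|\,r_x^{-2}.$$
It suffices to take $x\in Z_j$ in this supremum. Let $\Gamma(x,y)$ be the
Green function of $\Delta+1$ on $Z$, where $\Delta=d^*d$. It is at most
$Cr_x^{-2}$, and is comparable to $r_x^{-2}$ at bounded distances. For a
section $v$ of a bundle with any metric connection we have
$$\int_{Z_j}|v|^2r_x^{-2}\le C\|v\|^2_{H^1(Z_j)},\qquad
\int_{Z_j}|h||v|^2\le C[h]_j\|v\|^2_{H^1(Z_j)}.\eqno(1)$$
Indeed, Kato's inequality $|d|v||\le|\nabla v|$ reduces both statements to
functions. The first is then Hardy's inequality. The second follows from
Schur's test for the kernel $|h(x)|^{1/2}\Gamma(x,y)|h(y)|^{1/2}$ on $Z_j$,
with test function $|h|^{1/2}$.

\sub{2.1 The basic instanton}

Orient the quaternions so that $d\bar x\wedge dx$ is anti-self-dual. The
basic $SU(2)$ instanton of size $\lambda$ is
$$a_\lambda=\frac{\lambda^2}{\lambda^2+|x|^2}\,
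\frac{{\rm Im}(x\,d\bar x)}{|x|^2}.$$
It extends smoothly over the origin on the bundle with transition function
$x/|x|$. Its curvature is at most $C\lambda^2(\lambda+|x|)^{-4}$, and
$$a_\lambda=\lambda^2\xi+O(\lambda^4|x|^{-5}),\qquad
\xi={\rm Im}(x\,d\bar x)/|x|^4.$$
Let $\chi$ be a compactly supported radial function equal to $1$ near the
origin. Integrating coefficients over $\R^4$ gives
$$\int d\chi\wedge\xi=-\frac{\pi^2}2\,dx\wedge d\bar x=:m.\eqno(2)$$
The element $m\in\Lambda^+\otimes\mathfrak{su}(2)$ has rank three.

Let $\rho\colon SU(2)\to G$ be a principal homomorphism [Ko]. It fixes no
nonzero vector of $\mathfrak g$, and so is nontrivial on each simple factor
$\mathfrak g_a$. The operators ${\rm Ad}(g)$ span $\bigoplus_a{\rm
End}(\mathfrak g_a)$, because the $\mathfrak g_a$ are distinct absolutely
irreducible representations. Hence the conjugates of $\rho_*m$ span
$\Lambda^+\otimes\mathfrak g$. Their average is zero, so zero is interior to
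their convex hull. We can therefore choose conjugates $\rho_1,\dots,\rho_N$
of $\rho$, numbers $c_\nu>0$ and linear forms $l_\nu$ such that the elements
$m_\nu=\rho_{\nu*}m$ satisfy
$$\sum c_\nu m_\nu=0,\qquad\sum l_\nu(w)m_\nu=w\quad\mbox{for all }
w\in\Lambda^+\otimes\mathfrak g.\eqno(3)$$

\sub{2.2 The patched connection}

Choose a maximal $\delta$-separated set $\{x_i\}$ among the points of $W$ at
distance at least $\delta$ from $\partial W$. Its Voronoi cells in $W$
satisfy $B(x_i,\delta/2)\subset Q_i\subset B(x_i,2\delta)$. On each
$B(x_i,2\delta)$ fix oriented normal coordinates and a $\theta$-parallel
trivialisation of the bundle. Inside $B(x_i,\delta/2)$ fix $N$ disjoint
coordinate balls $U_{i\nu}$ of radius $\delta/4N$. Define sizes by
$$\lambda_{i\nu}^2=\vol(Q_i)\big(Mc_\nu-l_\nu(F^+_{\widehat A}(x_i))\big).
\eqno(4)$$
For large $M$ they satisfy $C^{-1}M\delta^4\le\lambda_{i\nu}^2\le
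CM\delta^4$.

Let $\chi_0$ be a cutoff equal to $1$ on $[0,\frac12]$ and supported in
$[0,1)$. On $U_{i\nu}$ measure $x$ from the centre, and write
$\lambda=\lambda_{i\nu}$, $\chi=\chi_0(4N|x|/\delta)$ and
$\psi=1-\chi_0(|x|/2\lambda)$. In the chosen trivialisation set
$$A'=\psi\widehat A+\chi\,\rho_{\nu*}a_\lambda.$$
Outside the balls set $A'=\widehat A$ and $\psi=1$. Then $A'$ is a smooth
connection on a bundle $P'$ over $Z$, which agrees with $\R\times P$ away
from the centres. The bundle $P'$ does not depend on $A$, and $A'$ depends
continuously on $A$. From now on $\nabla$ and the $H^1$ norms refer to $A'$.

\stm{Lemma 2.1}{\it We have $\|A'-\theta\|_{L^2(W)}\le C_M$. Moreover
$F^+_{A'}=f_1+f_2$, where $f_1,f_2$ are smooth and supported in $W$, and}
$$|f_1|\le C_M,\qquad f_1\to0\mbox{ \it weakly as }\delta\to0,\qquad
[f_2]_{-1}\le C_M\delta.$$

\pf The first bound follows from $\|a_\lambda\|_{L^2}^2=C\lambda^2$. Put
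$$f_1=\psi F^+_{\widehat A}+\sum_{i,\nu}\lambda_{i\nu}^2
(d\chi\wedge\rho_{\nu*}\xi)^+.$$
It is bounded by $C_M$. By (2), (3) and (4), its integral over $Q_i$ in the
chosen frames has norm at most $C_M\delta^5$. Hence its pairing with any
fixed smooth section is $o(1)$.

The remainder $f_2$ is supported in the balls, where we claim that
$$|f_2|\le C_M\lambda^2(\lambda+|x|)^{-3}.$$
The errors from $\psi$ are $O(\lambda^{-1})$ and lie in $|x|\le2\lambda$. The
commutator of $\psi\widehat A$ with $a_\lambda$ is $O(\lambda^2|x|^{-3})$ and
lies in $|x|\ge\lambda$. The metric differs from the Euclidean one by
$O(\delta^2)=O(\lambda)$, which bounds the self-dual curvature of $a_\lambda$
as required. The remaining errors from $\chi$ are $O(\lambda^4\delta^{-6})$.
This proves the claim.

It follows that any one ball contributes at most $C_M\lambda$ to
$\int|f_2|r_x^{-2}$, and that $f_2$ has $L^1$ norm at most $C_M\delta^5$ on
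each ball. A bounded number of balls lie within $10\delta$ of $x$. The others
contribute at most $C_M\delta\int_Wr_x^{-2}$ in total.\qed

For $v\in\Omega^+(\ad P')$, let $F^+_{A'}\cdot v$ denote the term containing
the curvature of $A'$ in the Weitzenb\"ock formula for $2d_{A'}^+d_{A'}^*$.
Only the self-dual part of that curvature occurs in this formula [FU].

\stm{Lemma 2.2}{\it For small $\delta$ and smooth $v\in\Omega^+(\ad P')$,}
\begin{itemize}
\item[(a)] $\big|\int\langle f_1,v\rangle\big|\le o(1)\|v\|_{H^1(W)}$,
\item[(b)] $\big|\int\langle F^+_{A'}\cdot v,v\rangle\big|\le
o(1)\|v\|^2_{H^1(W)}$,
\item[(c)] $M\|v\|^2_{L^2(W)}\le C\|\nabla v\|^2_{L^2(J)}$.
\end{itemize}

\pf Take any sequence of triples $(\delta,A,v)$ with $\delta\to0$ and
$\|v\|_{H^1(W)}\le1$. By the inequalities of Kato and Sobolev, $v$ is bounded
in $L^4(W)$. Regard it as a section of the original bundle away from the
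centres. Then
$$\nabla_\theta v=\nabla v-[A'-\theta,v]$$
is bounded in $L^{4/3}(W)$ by Lemma 2.1. This identity holds weakly across
the centres, since each $v$ is bounded. Rellich's theorem gives a subsequence
converging in $L^1$, and hence in $L^2$. As $f_1$ is bounded and tends weakly
to zero, both $\int\langle f_1,v\rangle$ and $\int\langle f_1\cdot
v,v\rangle$ tend to zero. This proves (a). It also proves (b), since (1)
bounds the contribution of $f_2$.

For (c), let $U=B(x_i,2\delta)$ and let $D$ be the ball of radius
$\lambda=\lambda_{i1}$ at the centre of $U_{i1}$. On $D$ the connection is
$\rho_{1*}a_\lambda$, whose adjoint bundle has no nonzero parallel section.
By scaling,
$$\int_D|v|^2\le C\lambda^2\int_D|\nabla v|^2.$$
If $\bar v$ is the mean of $|v|$ over $U$, then $\||v|-\bar v\|_{L^4(U)}\le
C\|\nabla v\|_{L^2(U)}$. H\"older's inequality on $D$ now gives
$\lambda^2\bar v^2\le C\|\nabla v\|^2_{L^2(U)}$. Consequently
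$$\int_U|v|^2\le C(\delta^4\lambda^{-2}+\delta^2)\int_U|\nabla v|^2
\le\frac CM\int_U|\nabla v|^2.$$
The balls $U$ cover $W$ with bounded overlap, so we may sum over $i$.\qed

\sect{3. Linear estimates}

\sub{3.1 A weight adapted to the flow line}

Let $\ell(t)$ be the supremum, over $|s-t|\le1$, of the $L^2$ operator norm
of $b\mapsto*[\partial_s\widehat A(s)\wedge b]$. Let $\tilde\ell$ be its
convolution with a fixed smooth probability density supported in $[-1,1]$.
Set
$$\omega(t)=(1+t^2)^{-1},\qquad\sigma=\omega+\tilde\ell.$$
By Lemma 1.3 there is a number $\mu$ such that $\mu\ge1+\int_\R\sigma$ for
all $A\in\SS$. Define $\varphi$ by
$$\varphi(0)=0,\qquad\varphi'(t)=\int_0^t\sigma+\mu(2\beta(t)-1).$$
Then $e^\varphi\le Ce^{-|t|}$, and $\varphi''=\sigma$ outside $[-1,0]$. The
function $\varphi'$ and each of its derivatives are uniformly bounded. Also
$\varphi$ depends continuously on $A$ in $C^\infty_{\rm loc}$.

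On $\Omega^+(\ad P')$ consider $\D=e^\varphi d_{A'}^*e^{-\varphi}$, with
adjoint $\D^*=e^{-\varphi}d_{A'}^+e^\varphi$. The Weitzenb\"ock formula
becomes
$$2\D^*\D v=\nabla^*\nabla v+F^+_{A'}\cdot v+S_1\nabla v+S_0v.\eqno(5)$$
Here $S_0,S_1$ depend only on the metric and on $\varphi',\varphi''$, so they
are uniformly bounded. A norm without a subscript will be that of $L^2(Z)$.

\stm{Proposition 3.1}{\it One can fix $M$ so that, for all small $\delta$,
all $A\in\SS$ and all compactly supported $v$,}
$$\int_Z\omega\,(|v|^2+|\nabla v|^2)\le C\|\D v\|^2.$$

\pf Pair (5) with $\omega v$, use $|\omega'|\le\omega$, and apply Lemma
2.2(b) to $\omega^{1/2}v$. For $\delta$ small in terms of $M$ this gives
$$\int\omega|\nabla v|^2\le C\|\D v\|^2+C\int\omega|v|^2,\eqno(6)$$
with $C$ independent of $M$.

Suppose next that $v$ vanishes on $W$. On its support $A'=\widehat A$. Write
$v=dt\wedge b+*b$ and $L=*d_{\widehat A(t)}+\varphi'$. The two components of
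$\D v$ give
$$|\D v|^2=|\dot b-Lb|^2+|d^*_{\widehat A(t)}b|^2.$$
The operator $L$ is symmetric, and $\dot L\ge\omega$ outside $[-1,0]$ by the
choice of $\varphi$. Hence
$$\|\D v\|^2\ge-2\int\langle\dot b,Lb\rangle=\int\langle\dot Lb,b\rangle
\ge\frac12\int\omega|v|^2.\eqno(7)$$

Now let $v$ be general, and let $\tau$ denote distance to $W$. For
$0<\epsilon<1$ choose a logarithmic cutoff $\zeta(\tau)$ that vanishes near
$\tau=0$, equals $1$ for $\tau\ge\epsilon$, and satisfies
$|\zeta'|\le\epsilon/\tau$. Note that $1-\zeta\le\epsilon/\tau$ as well.
Apply the one dimensional Hardy inequality to the difference between $|v|$
and its value on $\partial W$. We obtain
$$\int_{Z-W}\big(|\zeta'|^2+(1-\zeta)^2\big)|v|^2\le
C\epsilon^2\|\nabla v\|^2_{L^2(J)}+C_\epsilon\|v\|^2_{L^2(\partial W)}.$$
The trace inequality and Lemma 2.2(c) give
$$\|v\|^2_{L^2(\partial W)}\le C\|v\|_{L^2(W)}\|v\|_{H^1(W)}
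\le CM^{-1/2}\|\nabla v\|^2_{L^2(J)}.$$
Applying (7) to $\zeta v$, and Lemma 2.2(c) on $W$, we conclude that
$$\int\omega|v|^2\le C\|\D v\|^2+
(C\epsilon^2+C_\epsilon M^{-1/2})\|\nabla v\|^2_{L^2(J)}.$$
Choose $\epsilon$ small and then $M$ large. By (6) the last term can be
absorbed.\qed

From now on $M$ is fixed, and constants may depend on it.

\sub{3.2 Pointwise estimates}

Put $\langle j\rangle=1+|j|$ and define weighted versions of Taubes' norms by
$$\|h\|_*=\sum_j\langle j\rangle[h]_j,\qquad
\|v\|_{**}=\sup_j\ \langle j\rangle^{-1}
\Big(\sup_{Z_j}|v|+\big[|\nabla v|^2\big]_j^{1/2}\Big).$$

\stm{Proposition 3.2}{\it Let $\delta$ be small. If $\|h\|_*<\infty$, then
$\D^*\D v=h$ has exactly one weak solution $v=\T h$ in $H^1_{\rm loc}$ with
$\int\omega|v|^2<\infty$. It satisfies
$$\|\omega^{1/2}v\|+\|v\|_{**}\le C\|h\|_*.$$
Moreover $\|\T(e^{-\varphi}F^+_{A'})\|_{**}=o(1)$.}

\pf For uniqueness, let $v$ solve the homogeneous equation and put
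$\chi_n=\chi_0(|t|/n)$. Testing against $\chi_n^2v$ gives
$$\|\D(\chi_nv)\|^2=\|[\D,\chi_n]v\|^2\le
C\int_{|t|\ge n/2}\omega|v|^2\longrightarrow0.$$
Thus $v=0$ by Proposition 3.1.

For existence suppose first that $h$ is smooth and compactly supported. By
Cauchy--Schwarz, (1) and Proposition 3.1, every test section $v$ satisfies
$$\int|h||v|\le C\sum_j[h]_j\|v\|_{H^1(Z_j)}\le C\|h\|_*\|\D v\|.$$
Complete the test sections in the norm $\|\D v\|$. Proposition 3.1 remains
valid on the completion, and the Riesz theorem gives a solution there with
$\|\D v\|\le C\|h\|_*$. It is smooth, and interior estimates on the two ends
show that $\|v\|_{**}$ is finite.

Equation (5) implies
$$\Delta|v|^2+|\nabla v|^2\le C(1+|f_2|)|v|^2+4|h||v|.$$
Let $x\in Z_j$ and $Z'_j=[j-2,j+3]\times Y$. Multiply by $\Gamma(x,\cdot)$
and by a cutoff supported in $Z_j'$ and equal to $1$ on $[j-1,j+2]\times Y$,
and integrate. Using (1), Lemma 2.1 and Proposition 3.1, we get
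$$|v(x)|^2+\int_{Z_j}\frac{|\nabla v|^2}{r_x^2}\le
C\langle j\rangle^2\|\D v\|^2+C\delta\sup_W|v|^2+
C\int_{Z_j'}\frac{|h||v|}{r_x^2}.\eqno(8)$$
Therefore
$$\|v\|_{**}^2\le C\|h\|_*^2+C\delta\|v\|_{**}^2+C\|h\|_*\|v\|_{**},$$
which gives the required bound.

By truncation and mollification, a general $h$ is the $L^1_{\rm loc}$ limit
of smooth compactly supported $h_n$ with $\|h_n\|_*\le2\|h\|_*$. A weak limit
of the $\T h_n$ is a solution, and the bounds pass to this limit.

For the last claim, $\|e^{-\varphi}f_2\|_*=o(1)$ by Lemma 2.1. It remains to
consider $h=e^{-\varphi}f_1$ and $v=\T h$. Lemma 2.2(a) gives
$$\|\D v\|^2=\int\langle f_1,e^{-\varphi}v\rangle\le o(1)\|\D v\|,$$
so $\|\D v\|=o(1)$. Since $h$ is bounded and supported in $W$, the last term
of (8) is at most $C\|\D v\|$, by (1). Thus (8) gives $\|v\|_{**}=o(1)$.\qed

\sect{4. Construction of the cap}

We use the regularity theorem for small solutions of diagonal elliptic
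systems.

\stm{Theorem}([HW]; see also [Gi]) {\it Let $w\in H^1\cap L^\infty$ be a weak
solution of $\Delta w=f(x,w,\nabla w)$ on a ball, where the Laplacian of a
smooth metric acts on each component, $f$ is smooth, and $|f|\le C_1|\nabla
w|^2+C_2$. If $C_1\sup|w|$ is below a constant depending only on the metric,
then $w$ is smooth. Its derivatives on smaller balls are bounded in terms of
the metric, $f$ and $\sup|w|$.}
\vspace{3mm}

\noindent{\it Proof of Proposition 1.4.} Put $a=e^\varphi\D v$. The
connection $A'+a$ is anti-self-dual provided that
$$v=v_0+Q(v,v),\eqno(9)$$
where
$$v_0=-\T(e^{-\varphi}F^+_{A'}),\qquad
Q(v,v')=-\frac12\T\big(e^\varphi[\D v\wedge\D v']^+\big).$$
We have
$$\big[e^\varphi|\D v||\D v'|\big]_j\le
Ce^{-|j|}\langle j\rangle^2\|v\|_{**}\|v'\|_{**}.$$
By Proposition 3.2, it follows that $\|Q(v,v')\|_{**}\le
C_0\|v\|_{**}\|v'\|_{**}$, with $C_0$ independent of $A$ and $\delta$. Also
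$\|v_0\|_{**}=o(1)$. For small $\delta$ the contraction principle gives a
unique solution of (9) with $\|v\|_{**}\le1/(4C_0)$, and this solution has
$\|v\|_{**}=o(1)$.

{\em Regularity and decay.} The section $w=e^\varphi v$ satisfies $|w|\le
o(1)(1+|t|)e^{-|t|}$. By (5), in local orthonormal frames it solves a system
as in the quoted theorem, with $C_1$ independent of $\delta$. Fix $\delta$ so
small that the theorem applies. Then $w$ is smooth, with bounds on all
derivatives that are uniform in $A$ and along $Z$. Outside $W$ we may now
regard its equation as a homogeneous linear elliptic system whose
coefficients have bounded derivatives. Interior estimates give
$$\|a\|_{C^k(Z_j)}\le C_ke^{-|j|/2}.\eqno(10)$$

{\em Continuity.} Let $A_n\to A$ in $\SS$. The patched connections and the
weights converge in $C^\infty_{\rm loc}$. By the uniform bounds, every
subsequence of the solutions $v_n$ has a further subsequence converging in
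$C^\infty_{\rm loc}$. The limit $v$ solves the differential equation
belonging to $A$. Fatou's lemma gives $\|v\|_{**}\le1/(4C_0)$ and
$\int\omega|v|^2<\infty$. By uniqueness in Proposition 3.2, $v$ solves (9),
and so it is the solution assigned to $A$. Thus the instanton $A'+a$ depends
continuously on $A$.

{\em Temporal gauge.} Outside $W$ we have $P'=\R\times P$, and the $dt$
component of $A'+a$ decays as in (10). Parallel transport from $t=-\infty$
therefore defines an isomorphism $\R\times P\to P'$. It converges
exponentially to the identity as $t\to-\infty$, and to a gauge transformation
$u_A^{-1}$ as $t\to+\infty$. Let $A^\sharp$ be the pull-back of $A'+a$. It is
a flow line. The stated estimates, and the continuity of $A^\sharp$ and
$u_A$, follow from (10) and compactness of $\SS$.

Finally, all the connections $A'+a$ live on the same bundle $P'$. Join each
by a straight line to the one constructed from the constant flow line
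$\theta$. Parallel transport from $-\infty$ to $+\infty$ for the connections
on this line gives a homotopy from $u$ to $u_\theta$.\qed

\sect{5. Proof of the conjecture}

\sub{5.1 Capping piecewise flow lines}

Let $\gamma\colon[0,e]\to\K$ be a piecewise flow line. Its end point need not
be flat. There is a unique $A\in\SS$ with $A(0)=\gamma(e)$. If $\gamma(e)$ is
flat, $A$ is constant. Otherwise $A$ is the last piece of $\gamma$, which
takes infinite time to leave its flat initial point, by Lemma 1.2. Let
$\gamma'$ be the part of $\gamma$ ending at $A(-\infty)$, and define
$$\gamma^\sharp=\gamma'*A^\sharp,$$
with $A^\sharp$ reparametrised as in Definition 1.1. This is a piecewise flow
line from $\gamma(0)$ to $u_A\theta$. For composable paths, including a path
$\gamma_2$ of length zero, the definition gives
$$(\gamma_1*\gamma_2)^\sharp=\gamma_1*\gamma_2^\sharp.\eqno(11)$$

\stm{Lemma 5.1}{\it The map $\gamma\mapsto\gamma^\sharp$ is continuous.}

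\pf Let $\gamma_n\to\gamma$. Then $A_n\to A$ by Lemma 1.3, so the end points
and the lengths of the $\gamma_n^\sharp$ converge. We claim that any sequence
of points $q_n$ on $\gamma_n^\sharp$ has a subsequence converging to a point
of $\gamma^\sharp$. This suffices, because the paths are parametrised by the
continuous function $\cs$.

If $q_n=A_n^\sharp(t_n)$, with $t_n$ bounded or $t_n\to+\infty$, the claim
follows from Proposition 1.4. After passing to a subsequence, the remaining
cases are that $t_n\to-\infty$, or that $q_n$ lies on $\gamma_n'$. In both,
$q_n$ is asymptotic to a point $q_n'$ of $\gamma_n$, and
$\cs(q_n')\ge\cs(A_n(t))$ for each fixed $t$ and all large $n$. A subsequence
converges to a point $q$ of $\gamma$ with $\cs(q)\ge\cs(A(-\infty))$. Such a
point lies on $\gamma'$.\qed

\sub{5.2 The classifying space}

The next result contains the theorem of the introduction.

\stm{Theorem 5.2}{\it For every nonempty $\G$-invariant set $R$ of flat
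connections, $B\widetilde\C_R$ is weakly contractible and $B\C_R\to\B(Y)$ is
a weak homotopy equivalence.}

\pf Thick realisation preserves degreewise weak equivalences. Replacing the
spaces of the nerve by their singular complexes, we see that every homotopy
class in $B\widetilde\C_R$ is carried by a subspace $\|K_\bullet\|$ of the
following kind: the $K_n$ are compact sets of $n$-simplices of the nerve,
closed under faces and empty for large $n$. It suffices to show that the
inclusion of such a subspace is null-homotopic.

Choose $\theta\in R$, and let $\K$ consist of $\theta$ and the points of all
paths occurring in $K_\bullet$. Use the caps constructed for this compact
set. We shall transfer barycentric weight from the last vertices of a simplex
to the end of a cap, placing the cap at the centre of mass of the transferred
weight.

Let $(\gamma_1,\dots,\gamma_n)\in K_n$ and $p\in\Delta^n$, with $\gamma$ and
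$s_i$ as in section 1. Put $r_i=p_0+\cdots+p_i$ and $r_{-1}=0$. For
$0<\tau\le1$ set
$$p_i'=\min(r_i,1-\tau)-\min(r_{i-1},1-\tau),\qquad
c=\frac1\tau\sum_i(p_i-p_i')s_i.$$
Choose $j$ with $r_{j-1}\le1-\tau\le r_j$. Then $p_i'=p_i$ for $i<j$ and
$p_i'=0$ for $i>j$. In particular $s_j\le c\le s_n$. Define
$$H_\tau=\big[\gamma_1,\dots,\gamma_j,(\gamma|_{[s_j,c]})^\sharp;\
p_0',\dots,p_j',\tau\big],\eqno(12)$$
where the restricted path is translated to start at parameter zero. Its last
vertex lies in $\G\theta\subset R$.

If $j<j'$ are both admissible, then $p_i'=0$ for $j<i\le j'$. By (11) the two
formulas agree. If some $p_i$ vanishes, choose an admissible $j$ with
$p_j>0$. Deleting the $i$-th vertex then leaves the capped path unchanged, so
(12) respects the face identifications. By Lemma 5.1, $H$ is continuous for
$\tau>0$.

To include $\tau=0$, fix $j$ and regard $c\in[s_j,s_n]$ as an additional
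variable, subject to $\tau c=\sum(p_i-p_i')s_i$. Formula (12) is continuous
on the resulting compact parameter space. At $\tau=0$ the last vertex has
weight zero, and the value is $[\gamma_1,\dots,\gamma_n;p]$ whatever $c$ is.
Hence $H$ extends continuously, with $H_0$ the inclusion.

At $\tau=1$ the point (12) is the object $u_A\theta$, where $A\in\SS$ is
determined by $A(0)=\ev[\gamma_1,\dots,\gamma_n;p]$. Thus $H_1$ factors as
$$\|K_\bullet\|\longrightarrow\SS\stackrel{u}{\longrightarrow}\G
\longrightarrow R\subset B\widetilde\C_R.$$
It is null-homotopic by Proposition 1.4. So $B\widetilde\C_R$ is weakly
contractible.

The pull-back of the principal bundle $\A\to\B(Y)$ along $B\C_R\to\B(Y)$ is
$B\widetilde\C_R$. Indeed, this holds over each space of simplices by
equivariance of $\ev$, and passes to the realisation by local triviality.
Since $\A$ is contractible, this pull-back is the homotopy fibre of
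$B\C_R\to\B(Y)$. The second claim follows.\qed

\sub{5.3 Stabilisation of the moduli spaces}

For flat connections $\alpha$ and $\theta$, let $\M(\alpha,\theta)$ be the
space of pairs $(g,\gamma)$, where $g\in\G$ and $\gamma$ is a piecewise flow
line from $g\alpha$ to $\theta$. This is the moduli space of broken
instantons of all charges, with their limits identified with $\alpha$ and
$\theta$. Put $\hol(g,\gamma)=g$. If we allow arbitrary paths $\gamma$, then
$\hol$ becomes a homotopy equivalence to $\G$, because $\A$ is affine. Thus
$$\hol\colon\M(\alpha,\theta)\longrightarrow\G$$
represents the inclusion of instantons into all connections on the cylinder.
Concatenation with $I=(g',\gamma')\in\M(\theta,\theta)$ is the map
$$t_I(g,\gamma)=(g'g,\ (g'\gamma)*\gamma').$$
It covers left translation by $\hol(I)$.

\stm{Theorem 5.3}{\it Let $K\subset\G$ and $L\subset\hol^{-1}(K)$ be compact.
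There are an instanton $I\in\M(\theta,\theta)$ and a map $s\colon
K\to\M(\alpha,\theta)$ such that
$$\hol\circ s\simeq\big(g\mapsto\hol(I)g\big),\qquad
s\circ\hol|_L\simeq t_I|_L.$$
In particular, every homotopy or homology class killed by $\hol$ is killed by
some $t_I$, and every class of $\G$, after translation by some $\hol(I)$, is
represented by instantons.}

\pf Choose a compact $\K$ containing $\theta$, the set $K\alpha$ and all
paths occurring in $L$. For $g\in\G$ and a piecewise flow line $\gamma$ in
$\K$, with associated $A\in\SS$, put
$$\Psi(g,\gamma)=(u_A^{-1}g,\ u_A^{-1}\gamma^\sharp).$$
If $\gamma$ starts at $g\alpha$, this lies in $\M(\alpha,\theta)$. Regarding
flat connections as paths of length zero, set $I=\Psi(1,\theta)$ and
$s(g)=\Psi(g,g\alpha)$.

We have $\hol(s(g))=u_{g\alpha}^{-1}g$ and $\hol(I)=u_\theta^{-1}$, so
Proposition 1.4 gives the first homotopy. For $(g,\gamma)\in L$, with
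$\gamma$ of length $e$, consider
$$\Psi(g,\gamma|_{[0,\tau e]}),\qquad0\le\tau\le1.$$
This is continuous by Lemma 5.1. It equals $s(g)$ at $\tau=0$, and equals
$t_I(g,\gamma)$ at $\tau=1$ by (11).\qed

\stm{Corollary 5.4}{\it Let $P$ be trivial, and let $\M(Y)$ be the monoid of
endomorphisms of the product connection in $\C(Y)$. For every metric on $Y$
there is a weak homotopy equivalence}
$$\Omega B\M(Y)\simeq{\rm Map}_*(Y,G).$$

\pf Let $R$ be the gauge orbit of the product connection. It is a single
$\G_0$-orbit, so $\C_R$ is the monoid $\M(Y)$. By Theorem 5.2,
$\Omega B\M(Y)\simeq\Omega\B(Y)\simeq\G_0\simeq{\rm Map}_*(Y,G)$.\qed

\vspace{3mm}
\centerline{\large\bf References}
\vspace{3mm}
\parindent=0pt\parskip=2mm

[AN] Agmon, S. -- Nirenberg, L. {\em Lower bounds and uniqueness theorems for
solutions of differential equations in a Hilbert space}, Comm. Pure Appl.
Math. {\bf 20} (1967) 207--229

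[AJ] Atiyah, M. F. -- Jones, J. D. S. {\em Topological aspects of Yang--Mills
theory}, Comm. Math. Phys. {\bf 61} (1978) 97--118

[BHMM] Boyer, C. P. -- Hurtubise, J. C. -- Mann, B. M. -- Milgram, R. J. {\em
The topology of instanton moduli spaces. I. The Atiyah--Jones conjecture},
Ann. of Math. {\bf 137} (1993) 561--609

[CL] Calle, M. E. -- Liu, F. {\em On the classifying space of a Morse flow
category}, arXiv:2603.23695

[CM] Cioranescu, D. -- Murat, F. {\em Un terme \'etrange venu d'ailleurs},
Coll\`ege de France Seminar II, Res. Notes in Math. {\bf 60}, Pitman (1982)
98--138

[CJS1] Cohen, R. L. -- Jones, J. D. S. -- Segal, G. B. {\em Floer's infinite
dimensional Morse theory and homotopy theory}, The Floer Memorial Volume,
Progr. Math. {\bf 133} (1995) 297--325

[CJS2] Cohen, R. L. -- Jones, J. D. S. -- Segal, G. B. {\em Stability for
holomorphic spheres and Morse theory}, arXiv:math/9904185

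[Do] Donaldson, S. K. {\em The approximation of instantons}, Geom. Funct.
Anal. {\bf 3} (1993) 179--200

[FU] Freed, D. S. -- Uhlenbeck, K. K. {\em Instantons and four-manifolds},
Springer (1984)

[Ga] Gasparim, E. {\em The Atiyah--Jones conjecture for rational surfaces},
Adv. Math. {\bf 218} (2008) 1027--1050

[Gi] Giaquinta, M. {\em Multiple integrals in the calculus of variations and
nonlinear elliptic systems}, Ann. of Math. Studies {\bf 105}, Princeton
(1983)

[Gr] Gravesen, J. {\em On the topology of spaces of holomorphic maps}, Acta
Math. {\bf 162} (1989) 247--286

[HW] Hildebrandt, S. -- Widman, K.-O. {\em Some regularity results for
quasilinear elliptic systems of second order}, Math. Z. {\bf 142} (1975)
67--86

[HM] Hurtubise, J. -- Milgram, R. J. {\em The Atiyah--Jones conjecture for
ruled surfaces}, J. Reine Angew. Math. {\bf 466} (1995) 111--143

[Ko] Kostant, B. {\em The principal three-dimensional subgroup and the Betti
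numbers of a complex simple Lie group}, Amer. J. Math. {\bf 81} (1959)
973--1032

[MT] Matsuo, S. -- Tsukamoto, M. {\em Instanton approximation, periodic ASD
connections, and mean dimension}, J. Funct. Anal. {\bf 260} (2011) 1369--1427

[MMR] Morgan, J. W. -- Mrowka, T. -- Ruberman, D. {\em The $L^2$-moduli space
and a vanishing theorem for Donaldson polynomial invariants}, International
Press (1994)

[Si] Simon, L. {\em Asymptotics for a class of non-linear evolution
equations, with applications to geometric problems}, Ann. of Math. {\bf 118}
(1983) 525--571

[Ta] Taubes, C. H. {\em The stable topology of self-dual moduli spaces}, J.
Diff. Geom. {\bf 29} (1989) 163--230

\end{document}
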